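\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\newcommand{\rtr}{\rtimes_{\mathrm r}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\supp}{supp}

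\begin{document}

\title[Novikov conjecture, diffeomorphisms and expanders]{The Novikov conjecture, arbitrary groups of diffeomorphisms and expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Novikov conjecture for every countable group of $C^1$ diffeomorphisms of a closed manifold. More precisely, the Baum--Connes assembly map of such a group is injective, integrally and with arbitrary coefficients. This removes the discreteness hypothesis from a theorem of Gong, Wu, Xie and Yu. The proof has two parts: the assembly map is injective for every group containing no weakly embedded expander, and groups of diffeomorphisms contain no such expander. The same conclusions hold for all countable left-orderable groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Novikov conjecture predicts that the higher signatures of a closed oriented manifold depend only on its oriented homotopy type. Higher index theory reduces it to a question about the fundamental group $\Gamma$. For each separable $\Gamma$-$C^*$-algebra $B$ there is the Baum--Connes assembly map
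\[
\mu_B\colon \Ktop_*(\Gamma;B)\longrightarrow K_*(B\rtr\Gamma),
\]
and we say that $\Gamma$ satisfies the \emph{strong Novikov conjecture with coefficients} if every $\mu_B$ is injective. This implies the \emph{rational strong Novikov conjecture}, that is, rational injectivity of $K_*(B\Gamma)\to K_*(C^*_{\mathrm r}\Gamma)$. The latter implies the Novikov conjecture, as well as the Gromov--Lawson conjecture for aspherical spin manifolds with fundamental group $\Gamma$ \cite{BCH}.

The purpose of this article is to prove the strong Novikov conjecture with coefficients for all countable groups of diffeomorphisms of a closed manifold $N$. For subgroups of Lie groups, Kasparov \cite{Ka} treated the discrete case, and Guentner, Higson and Weinberger \cite{GHW} later removed discreteness. We take the second step for $\Diff(N)$.

The study of this case goes back to Connes \cite{Co}, who proved homotopy invariance of the higher signatures coming from Gelfand--Fuchs classes. Gong, Wu and Yu \cite{GWY} proved the rational strong Novikov conjecture for geometrically discrete groups of volume-preserving diffeomorphisms. Gong, Wu, Xie and Yu \cite{GWXY} extended this to \emph{$\mu$-discrete} groups, those whose orbit map into the space of $L^2$-Riemannian metrics over a measure $\mu$ on $N$ is a coarse embedding. Tian and Yu \cite{TY} approached such spaces through embeddings of finite complexity. Deng and Tian \cite{DT} obtained integral injectivity under a weaker discreteness condition involving higher derivatives. The problem of treating all countable subgroups is raised in \cite{GWXY} and recorded as open in \cite{DT}. Our main theorem solves it.

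\begin{thmintro}\label{A}
Let $N$ be a closed smooth manifold. Every countable group of $C^1$ diffeomorphisms of $N$ satisfies the strong Novikov conjecture with coefficients.
\end{thmintro}

Compactness cannot be dropped. Every finitely generated group acts freely on a covering space of a closed surface, and the preprint \cite{OAI} constructs a finitely generated group whose reduced assembly map is not rationally injective. We make no claim about surjectivity of $\mu_B$.

The proof goes through coarse geometry. We call a countable group \emph{expander-free} if it contains no weakly embedded expander (Definition~\ref{def:exp}). Expanders obstruct coarse embeddability into Hilbert space, which is the hypothesis of \cite{Yu,STY}. They also obstruct the approaches through Lipschitz cohomology \cite{Dr} and Property~(H) \cite{KY,Br}. We show that their absence is already sufficient.

\begin{thmintro}\label{B}
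Every expander-free countable group satisfies the strong Novikov conjecture with coefficients.
\end{thmintro}

\begin{thmintro}\label{C}
The following countable groups are expander-free:
\begin{enumerate}
\item groups of $C^1$ diffeomorphisms of a closed smooth manifold;
\item left-orderable groups;
\item groups that coarsely embed into a Hilbert--Hadamard space;
\item extensions of expander-free groups by expander-free groups.
\end{enumerate}
\end{thmintro}

A metrically proper isometric action on a continuous field of Hilbert--Hadamard spaces gives a coarse embedding into a fiber \cite[Section~9]{GWXY}. So part~(3) removes the admissibility hypothesis from the second main theorem of \cite{GWXY}. Part~(4) extends an observation of Arzhantseva and Tessera, who constructed expander-free groups that do not coarsely embed into Hilbert space \cite{AT}. Together with Theorem~\ref{B} it extends Deng's theorem \cite{De} to iterated extensions. Part~(1) also shows that Gromov's groups containing expanders \cite{Gr} have no faithful $C^1$ action on a closed manifold.

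Here are the main ideas and their antecedents.
\begin{enumerate}
\item For Theorem~\ref{B} we work inside the Higson--Kasparov--Trout algebra \cite{HKT} of the regular representation. We deform its Bott vector field by a variable inner product until it is almost invariant. The absence of expanders provides suitable inner products at diffuse probability measures. As in \cite{GWY,GWXY}, the resulting Bott homomorphisms generate a proper algebra, and as in \cite{KY}, we need no Dirac element for that algebra. Undoing the deformation gives integral injectivity.

\item An expander in $\Gamma$ yields a cocycle over a probability space which behaves like a Kazhdan group: almost equivariant maps into Hilbert space are close to equivariant ones. In the spirit of Zimmer \cite{Zi} and Fisher--Silberman \cite{FS}, we obtain an equivariant family of frames on $N$, with no invariant volume assumed.

\item We show that equivariant maps into Hilbert space are governed by a locally compact group. By the solution of Hilbert's fifth problem and \cite{GHW}, this group is totally disconnected. This step replaces the discreteness hypothesis.

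\item The cosines of the angles of a Euclidean triangle sum to at least $1$. Combined with the spectral gap and the previous step, this forces the frames to lie over a single orbit. The problem passes to a point stabilizer, where Thurston's stability theorem applies.
\end{enumerate}

The paper is organized as follows. Section~\ref{s:prelim} collects preliminaries, and Section~\ref{s:free} derives an analytic property of expander-free groups. Sections~\ref{s:sections} and~\ref{s:structure} study equivariant maps over an expander, and Section~\ref{s:actions} applies the results to ordered groups and diffeomorphisms. Section~\ref{s:algebra}, which is independent of Sections~\ref{s:sections}--\ref{s:actions}, constructs the proper algebras. The main theorems are proved in Section~\ref{s:main}.

\section{Preliminaries}\label{s:prelim}

Throughout, $\Gamma$ is a countable group with a proper left-invariant metric $d$. We write $|x|=d(e,x)$, and $B(x,r)$ denotes a closed ball. Hilbert spaces are real and separable. Tensor products of $C^*$-algebras are minimal, and all gradings are forgotten. The norm on measures is the total variation norm, so that singular probability measures are at distance $2$.

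\subsection{Equivariant $KK$-theory and Bott periodicity}

The Rips complex $P_R(\Gamma)$ consists of the probability measures on $\Gamma$ whose support has diameter at most $R$. We have
\[
\Ktop_*(\Gamma;B)=\varinjlim_R KK_*^\Gamma(C_0(P_R(\Gamma)),B).
\]
A $\Gamma$-$C^*$-algebra is \emph{proper} if, for some locally compact proper $\Gamma$-space $W$, there is a nondegenerate equivariant homomorphism from $C_0(W)$ to the center of its multiplier algebra.

\begin{thm}[{\cite[Theorem~13.1]{GHT}, \cite{KS}}]\label{thm:proper}
If $B$ is a separable proper $\Gamma$-$C^*$-algebra, then $\mu_B$ is bijective.
\end{thm}

\begin{constr}[\cite{HKT}]\label{c:HKT}
Let $V=\R[\Gamma]$, with orthonormal basis $(\delta_x)_{x\in\Gamma}$ and the left regular action. For finite $F\subset\Gamma$, let $V_F$ be the subspace of vectors supported in $F$. Adjoin an invariant unit vector $e_0\perp V$. In the complex Clifford $C^*$-algebra $\Cl(\R e_0\oplus V)$, each vector $w$ is self-adjoint and $w^2=\|w\|^2$.

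Let $\cA(V_F)$ consist of the functions $a=a_0+e_0a_1$ on $[0,\infty)\times V_F$, where $a_0,a_1$ are $C_0$-functions with values in $\Cl(V_F)$ and $a_1(0,\cdot)=0$. This is the graded tensor product of $C_0(\R)$ and $C_0(V_F,\Cl(V_F))$. The \emph{radial extension} of $a$ to $[0,\infty)\times V$ is
\[
(t,p)\longmapsto a_0(\|w\|,p|_F)+\frac{w}{\|w\|}\,a_1(\|w\|,p|_F),\qquad w=te_0+p|_{\Gamma\setminus F}.
\]
The uniform closure of all radial extensions, over all $F$, is a separable nuclear $\Gamma$-$C^*$-algebra $\cA(V)$. The \emph{Bott homomorphism} $\beta_V\colon C_0(\R)\to\cA(V)$ is given by $\beta_V(f)(t,p)=f(te_0+p)$.
\end{constr}

The Dirac asymptotic morphism is a left inverse of $\beta_V$ in equivariant $E$-theory \cite{HKT,HK}, and $\Ktop$ can be computed in $E$-theory \cite[Appendix]{KS}. We use these results in the following form.

\begin{thm}\label{thm:bott}
For every separable $\Gamma$-$C^*$-algebra $B$, the homomorphism $\beta_V$ induces an injection $\Ktop_*(\Gamma;B\otimes C_0(\R))\to\Ktop_*(\Gamma;B\otimes\cA(V))$.
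\end{thm}

\subsection{Expanders and Hilbert--Hadamard spaces}

\begin{defn}[cf.\ \cite{AT}]\label{def:exp}
An \emph{expander} is a sequence of finite graphs $X_n$ of uniformly bounded degree, with $|X_n|\to\infty$, such that for some $h>0$ at least $h\min(|U|,|X_n\setminus U|)$ edges leave each $U\subset X_n$. A \emph{weak embedding} into $\Gamma$ is a sequence of uniformly Lipschitz maps $f_n\colon X_n\to\Gamma$ with
\[
\max_{\gamma\in\Gamma}|f_n^{-1}(\gamma)|/|X_n|\longrightarrow0.
\]
The group $\Gamma$ is \emph{expander-free} if no expander weakly embeds into it.
\end{defn}

This property does not depend on $d$ and passes to subgroups. An edge coloring gives involutions $t_i$ of $X_n$, indexed by a fixed finite set $I$, such that the edges are the pairs $\{v,t_iv\}$ with $t_iv\ne v$. By Cheeger's inequality there is a constant $C$ such that all Hilbert space valued functions on all $X_n$ satisfy
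\begin{equation}\label{eq:poincare}
\E\|F-\E F\|^2\le C\sum_{i\in I}\E\|F\circ t_i-F\|^2 .
\end{equation}
Here $\E$ denotes the average over $X_n$.

A \emph{Hilbert--Hadamard space} \cite{GWY} is a complete CAT(0) space whose tangent cones embed isometrically into Hilbert spaces. We place the tip of each cone at the origin. The logarithm $\log_b$ at a point $b$ is $1$-Lipschitz, and $\|\log_bx\|=d(b,x)$. The next lemma is well known; compare \cite{Gr,FS}.

\begin{lem}\label{lem:bary}
For each map $F$ from $X_n$ to a Hilbert--Hadamard space there is a point $b$ with $\E\, d(b,F)^2\le C\sum_i\E\, d(F\circ t_i,F)^2$.
\end{lem}

\begin{proof}
Let $b$ minimize $\E\, d(\cdot,F)^2$. The first variation formula along the geodesic from $b$ to $F(w)$ gives $\langle\E\log_bF,\log_bF(w)\rangle\le0$. Averaging over $w$ gives $\E\log_bF=0$. Now apply \eqref{eq:poincare} to $\log_bF$.
\end{proof}

\begin{cor}\label{cor:HH}
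A countable group that coarsely embeds into a Hilbert--Hadamard space is expander-free. In particular, countable abelian groups and countable linear groups are expander-free.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:bary}, uniformly Lipschitz maps $X_n\to\Gamma$ send half of $X_n$ into a set of bounded diameter, hence of bounded cardinality. Countable abelian groups coarsely embed into Hilbert space, and so do countable linear groups by \cite{GHW}.
\end{proof}

\section{Diffuse measures on expander-free groups}\label{s:free}

In this section we show that a measure with small atoms on an expander-free group can be spread out by a slowly varying map. The duality argument is in the tradition of \cite{Os,Te}, and the last step is the degree reduction of \cite{PY}.

\begin{prop}\label{prop:D}
Let $\Gamma$ be expander-free and let $R,\varepsilon>0$. There is $\delta>0$ with the following property. For every finite $E\subset\Gamma$ and every probability measure $m$ on $E$ with $\max m\le\delta$, there are unit vectors $(\xi_x)_{x\in E}$ in a Hilbert space such that
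\[
\|\xi_x-\xi_y\|\le\varepsilon\ \text{ if }d(x,y)\le R,
\qquad\Big\|\sum_xm(x)\xi_x\Big\|^2\le\frac12 .
\]
\end{prop}

\begin{proof}
Suppose that for each $n\ge2$ there is a counterexample $(E,m)$ with $\max m\le1/n$. Call a pair of distinct points \emph{close} if their distance is at most $R$. Call a partition of $E$ \emph{balanced} if its parts have $m$-mass at most $1/2$.

A random balanced partition defines unit vectors $\xi_x$, with $\langle\xi_x,\xi_y\rangle$ the probability that $x$ and $y$ lie in the same part. These vectors satisfy the second inequality. So some close pair is separated with probability greater than $a=\varepsilon^2/2$. By the minimax theorem, there is a probability weight $w$ on close pairs such that every balanced partition separates pairs of total weight greater than $a$. We may take $w$ rational. Choose positive rational numbers
\[
M(x)\ge m(x)+\sum_yw(x,y)\qquad\text{with}\qquad M(E)\le4,
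\]
and put $h=a/4$.

Start with $A=E$. As long as $m(A)>1/2$ and $A=U\sqcup U'$ with $w(U,U')<h\min(M(U),M(U'))$, discard one of $U,U'$ having $m$-mass at most $1/2$ and replace $A$ by the other. The total weight separated is at most $hM(E)\le a$, so the process cannot end in a balanced partition. It therefore ends with $m(A)>1/2$ and
\begin{equation}\label{eq:cheeger}
w(U,A\setminus U)\ge h\min(M(U),M(A\setminus U))\qquad(U\subset A).
\end{equation}

Let $x\in A$ and $U_k=A\cap B(x,kR)$. If $|B(e,kR)|\le n/4$, then $M(A\setminus U_k)\ge1/4$, and so
\[
M(U_{k+1}\setminus U_k)\ge w(U_k,A\setminus U_k)\ge h\min(M(x),1/4).
\]
The number of such $k$ tends to infinity with $n$, while $M(A)\le4$. Hence $\max_AM\to0$.

Let $q$ be a common denominator of $w$ and $M$. Replace each $x\in A$ by a cloud of $qM(x)$ vertices. Put on each cloud a graph of bounded degree and expansion at least $c$, where the degree bound and $c>0$ are absolute constants. Join the clouds of $x$ and $y$ by $qw(x,y)$ edges, so that each vertex meets at most one edge between clouds. Call the resulting graph $X_n$.

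Given $U\subset X_n$, let $\bar U$ be the union of the clouds in which $U$ has a majority, and let $k=|U\triangle\bar U|$. At least $ck$ edges inside clouds leave $U$. By \eqref{eq:cheeger}, at least $h(\min(|U|,|X_n\setminus U|)-k)-k$ edges between clouds leave $U$. So the graphs $X_n$ have expansion at least $hc/(c+h+1)$. The map sending each cloud to its point of $\Gamma$ is $R$-Lipschitz, and its fibers have relative size at most $2\max_AM\to0$. This is a weakly embedded expander, a contradiction.
\end{proof}

\section{Sections over an expander}\label{s:sections}

In this section and the next, we fix an expander $(X_n)$ and maps $f_n\colon X_n\to\Gamma$ such that all the elements
\[
c_{i,n}(v)=f_n(t_iv)f_n(v)^{-1}
\]
lie in one finite set. Composing a weak embedding with inversion gives such maps, and we again call the result a weak embedding.

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. Let $(\Omega,\mathbb P)$ be the ultraproduct of the $X_n$ with the Loeb measure; its points are written $v=(v_n)$. We use two standard facts (see \cite{ES}). The ultralimit of uniformly bounded real functions is measurable, and its mean is the ultralimit of their means. Conversely, a bounded measurable function from $\Omega$ to a Hilbert space is almost everywhere an ultralimit of uniformly bounded functions on the $X_n$.

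The $t_i$ act on $\Omega$ and preserve $\mathbb P$, and \eqref{eq:poincare} holds for bounded measurable functions on $\Omega$. In particular the action is ergodic: invariant measurable maps to standard Borel spaces are almost everywhere constant. Put $c_i(v)=\lim_\omega c_{i,n}(v_n)$.

\begin{defn}
A \emph{section} of a standard Borel $\Gamma$-space $Z$ is a measurable map $\sigma\colon\Omega\to Z$ with $\sigma(t_iv)=c_i(v)\sigma(v)$ for all $i$ and almost all $v$. A section of a countable $\Gamma$-set is called \emph{discrete}.
\end{defn}

Ergodicity has two consequences that we use repeatedly. First, a section whose law has an atom takes its values in one orbit, almost everywhere. Second, suppose that $\Gamma$ acts by homeomorphisms on a Polish space $Z$, and let $z_n\in Z$. The set where $\lim_\omega f_n(v_n)z_n$ exists is measurable and invariant. If it has positive measure, the limit exists almost everywhere and is a section.

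\begin{lem}\label{lem:T}
Let $\cH$ be an orthogonal representation of $\Gamma$.
\begin{enumerate}
\item For each bounded measurable $\xi\colon\Omega\to\cH$ there is a section $\xi'$ with
\[
\E\|\xi-\xi'\|^2\le C\sum_i\E\|\xi(t_iv)-c_i(v)\xi(v)\|^2.
\]
\item If $\xi$ is a section of $\cH$, or a discrete section, then for all $v,w$ in a conull set we have
\[
\xi(v)=\lim\nolimits_\omega f_n(v_n)f_n(w_n)^{-1}\xi(w),
\]
in norm or in the discrete topology, respectively.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\xi(v)=\lim_\omega\xi_n(v_n)$ with $\xi_n$ uniformly bounded. Let $\eta_n$ be the mean of $v\mapsto f_n(v)^{-1}\xi_n(v)$. Applying \eqref{eq:poincare} to this function gives
\[
\E\|\xi_n(v)-f_n(v)\eta_n\|^2\le C\sum_i\E\|\xi_n(t_iv)-c_{i,n}(v)\xi_n(v)\|^2.
\]
The weak ultralimit $\xi'(v)$ of $f_n(v_n)\eta_n$ is a section, and (1) follows from weak lower semicontinuity of the norm.

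A section $\xi$ has constant norm, so it is bounded. The same inequality then shows that $f_n(v_n)\eta_n\to\xi(v)$ in norm on a conull set. This gives (2). For a section of a countable set $D$, use $\cH=\ell^2(D)$.
\end{proof}

\begin{lem}\label{lem:lift}
Let $\tau$ be a section of $\Gamma/\Lambda$, and let $\rho$ be a homomorphism from $\Lambda$ to an expander-free group. Then $\tau$ lifts to a section of $\Gamma/\ker\rho$. If $\Lambda$ itself is expander-free, then $(f_n)$ is not a weak embedding.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:T}, $\tau(v)=\lim_\omega f_n(v_n)g_n\Lambda$ for some $g_n\in\Gamma$. Write $f_n(v)g_n=r_n(v)\ell_n(v)$, with $r_n(v)$ in a fixed transversal and $\ell_n(v)\in\Lambda$. Then $\lim_\omega r_n(v_n)$ exists in $\Gamma$ almost everywhere. Hence so does the ultralimit of
\[
\ell_n(t_iv_n)\ell_n(v_n)^{-1}=r_n(t_iv_n)^{-1}c_{i,n}(v_n)r_n(v_n).
\]

Choose $\varepsilon$ with $5C|I|\varepsilon^2<1/2$, and give the target of $\rho$ a proper right-invariant metric. There is $R$ such that, for $\omega$-almost all $n$ and all $i$, the points $\rho\ell_n(t_iv)$ and $\rho\ell_n(v)$ are within distance $R$ outside a proportion $\varepsilon^2$ of the vertices. Take $\delta$ from Proposition~\ref{prop:D}, which applies to right-invariant metrics by inversion. If the law of $\rho\ell_n$ had no atom larger than $\delta$, the function $v\mapsto\xi_{\rho\ell_n(v)}$ would have variance at least $1/2$. But \eqref{eq:poincare} bounds its variance by $5C|I|\varepsilon^2$.

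So there are $b_n\in\Lambda$ with $\rho\ell_n(v)=\rho(b_n)$ on a proportion at least $\delta$ of $X_n$. For these $v$ we have $f_n(v)g_nb_n^{-1}\ker\rho=r_n(v)\ker\rho$. Thus $\lim_\omega f_n(v_n)g_nb_n^{-1}\ker\rho$ exists on a set of positive measure, and it is the required lift. If $\rho$ is the identity of $\Lambda$, this limit takes some value in $\Gamma$ with positive probability. Then the largest fibers of the $f_n$ do not have relative size tending to $0$.
\end{proof}

\begin{cor}\label{cor:ext}
The class of expander-free groups is closed under extensions. It contains all countable subgroups of connected Lie groups.
\end{cor}

\begin{proof}
Let $\Lambda$ be normal in $\Gamma$, with $\Lambda$ and $\Gamma/\Lambda$ expander-free. For any $(f_n)$, the section of the one-point space lifts to $\Gamma/\Lambda$ by Lemma~\ref{lem:lift}. By the same lemma, $(f_n)$ is not a weak embedding. A subgroup of a connected Lie group is a central extension of a linear group, so Corollary~\ref{cor:HH} gives the second assertion.
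\end{proof}

We next consider families of measures. A sequence of measurable maps $\kappa_j$ from $\Omega$ to the probability measures on $Z$ is \emph{almost equivariant} if $\E\|\kappa_j(t_iv)-c_i(v)_*\kappa_j(v)\|\to0$ for each $i$.

\begin{lem}\label{lem:measures}
Let $(\kappa_j)$ be almost equivariant, and suppose that all $\kappa_j(v)$ are absolutely continuous with respect to a quasi-invariant probability measure $\tilde m$. Then there are sections $\xi_j$ of the quasi-regular representation $L^2(Z,\tilde m)$, of norm one for large $j$, such that $\lambda_j=\xi_j^2\tilde m$ satisfies $\E\|\lambda_j-\kappa_j\|\to0$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:T}(1) to $(d\kappa_j/d\tilde m)^{1/2}$ and normalize. Here we use $\|\sqrt a-\sqrt b\|_2^2\le\|a-b\|_1$ for densities, and $\|\xi^2-\eta^2\|_1\le2\|\xi-\eta\|_2$ for unit vectors.
\end{proof}

\begin{lem}\label{lem:cond}
Let $\theta$ be a section of $Z$ with law $m$. Let $\cP_1,\cP_2,\dots$ be a random, jointly measurable sequence of successively finer countable Borel partitions of $Z$. Assume the following.
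\begin{enumerate}
\item Almost surely the $\cP_j$ generate the Borel $\sigma$-algebra modulo $m$.
\item For all $j$ and $\gamma$, and each tuple $(z_1,\dots,z_k)$, the partitions of $\{1,\dots,k\}$ induced by $\cP_j$ through $(z_a)$ and through $(\gamma z_a)$ have the same law.
\end{enumerate}
Put $\kappa_j(z)=\mathbf E\,m(\,\cdot\mid\cP_j(z))$, where $\cP_j(z)$ is the part containing $z$ and $\mathbf E$ averages over the partitions. Then $(\kappa_j\circ\theta)$ is almost equivariant.
\end{lem}

\begin{proof}
For a nonzero measure $\lambda=gm\le m$, define $\kappa_j^\lambda$ in the same way, $\lambda$-almost everywhere. Summing over parts and using martingale convergence, we get
\begin{equation}\label{eq:mart}
\int\|\kappa_j^\lambda(z)-\kappa_j(z)\|\,d\lambda(z)\le\mathbf E\,\|g-\E_m(g\mid\cP_j)\|_{L^1(m)}\longrightarrow0.
\end{equation}
Moreover,
\[
\kappa_j^\lambda(z)(A)=\sum_{k\ge0}\mathbf E\big[\lambda(A\cap\cP_j(z))\,(1-\lambda(\cP_j(z)))^k\big].
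\]
By Fubini's theorem each term depends only on the laws in (2). Hence $s_*\kappa_j^\lambda(z)=\kappa_j^{s_*\lambda}(sz)$ for $s\in\Gamma$. Now let $\lambda$ be the image under $\theta$ of the restriction of $\mathbb P$ to $\{c_i=s\}$. Both $\lambda$ and $s_*\lambda$ are at most $m$. Apply \eqref{eq:mart} to both, and sum over the finitely many values $s$.
\end{proof}

\section{The structure of sections}\label{s:structure}

\begin{defn}
A map from $\Omega$ to a standard Borel space is \emph{prodiscrete} if it is measurable for the $\sigma$-algebra generated by the null sets and all discrete sections.
\end{defn}

A prodiscrete map is almost everywhere a function of countably many discrete sections. A limit in measure of prodiscrete real functions is prodiscrete.

\begin{thm}\label{thm:S}
Every section of an orthogonal representation $\cH$ is prodiscrete.
\end{thm}

\begin{proof}
The sections form a closed subspace $\cK$ of $L^2(\Omega;\cH)$, which we may assume is nonzero. The pointwise inner product of two sections is constant. By Bessel's inequality, for each $\eta\in\cH$ only countably many members $\xi$ of an orthonormal basis of $\cK$ have $\langle\xi(\cdot),\eta\rangle\ne0$. So $\cK$ is separable.

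Let $\cI$ be the Polish space of linear isometries $\cK\to\cH$, with $\Gamma$ acting by left multiplication. Evaluating an orthonormal basis gives a section $v\mapsto T_v$ of $\cI$, and each $\xi\in\cK$ satisfies $\xi(v)=T_v\xi$ almost everywhere. It suffices to show that this section is prodiscrete.

Let $m$ be its law. Put $\tilde m=\sum_\gamma a_\gamma\gamma_*m$, with $a_\gamma>0$ and $\sum a_\gamma=1$. This measure is quasi-invariant. It is ergodic, because invariant subsets of $\cI$ pull back to invariant subsets of $\Omega$. Fix a positive injective operator $J$ on $\cK$ of trace one.

\smallskip
\emph{Step 1. An almost symmetric coupling.}
The map $\iota(T)=TJ^{1/2}$ is a continuous equivariant injection of $\cI$ into the unit sphere of the space of Hilbert--Schmidt operators. Let $W_1,W_2,\dots$ be independent, jointly measurable, centered Gaussian processes on that space, with the inner product as covariance. Let $\cP_j$ partition $\cI$ by the signs of $W_1\circ\iota,\dots,W_j\circ\iota$.

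Condition (2) of Lemma~\ref{lem:cond} holds since the covariance is invariant. For fixed $T,T'$, the frequency with which their signs differ is almost surely $\angle(\iota T,\iota T')/\pi$. Let $T'$ range over a countable dense set and apply Fubini's theorem. Almost surely the signs then determine $m$-almost every $T$, which is condition~(1).

The measure $\int\delta_T\times\kappa_j(T)\,dm(T)$ is symmetric, being an average of measures $\sum_{P\in\cP_j}(m|_P\times m|_P)/m(P)$. By Lemmas~\ref{lem:cond} and~\ref{lem:measures}, there is a section $v\mapsto\lambda_v$ of probability measures $\lambda_v\ll\tilde m$ such that
\[
\Pi=\E\,(\delta_{T_v}\times\lambda_v)
\]
is within $1/5$ of its image under the flip of $\cI\times\cI$.

\smallskip
\emph{Step 2. There is a probability measure $\nu$ on the linear isometries of $\cK$ such that $\lambda_v$ is the image of $\nu$ under $h\mapsto T_vh$.}
The operators $G_v=\int TJT^*\,d\lambda_v(T)$ form a section of the representation on Hilbert--Schmidt operators on $\cH$. Take $v,w$ in the conull set of Lemma~\ref{lem:T}(2), and put $g_n=f_n(v_n)f_n(w_n)^{-1}$. Then $g_nG_wg_n^{-1}\to G_v$ in norm along $\omega$.

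If $G_w\zeta=a\zeta$ with $a>0$, then $(G_v-a)g_n\zeta\to0$. Since $G_v$ is compact, $g_n\zeta$ converges in norm along $\omega$. This defines an isometry from $\ker(G_w-a)$ to $\ker(G_v-a)$. It is onto, because these spaces are finite-dimensional and $v,w$ can be interchanged. For fixed $w$ and $\zeta$, the map $v\mapsto\lim_\omega g_n\zeta$ is a section of $\cH$. It follows that the range of $G_v$ lies in $T_v\cK$ for almost all $v$.

Since $J$ is positive and injective, $T\cK\subset T_v\cK$ for $\lambda_v$-almost all $T$. For these $T$ we have $T=T_vh$, where $h=T_v^*T$ is an isometry. The law of $h$ is an invariant function of $v$, so it is a constant $\nu$.

\smallskip
\emph{Step 3. A locally compact group.}
By Step 2, $\Pi$ is the law of $(T,Th)$ under $m\times\nu$. Apply the map $(T,T')\mapsto(T',T^*T')$ to $\Pi$ and to its flip. We find that the laws of $(Th,h)$ and $(T,h^*)$ are within $1/5$. Write $\nu^*$ for the law of $h^*$, and $mh$ for the right translate of $m$. Then
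\[
\|\nu-\nu^*\|\le\frac15,\qquad\int\|mh-m\|\,d\nu(h)\le\frac25 .
\]
The non-surjective isometries are $\nu^*$-null, so they have $\nu$-measure at most $1/5$. Those $h$ with $mh\perp m$ also have measure at most $1/5$.

For $h$ in the orthogonal group $O(\cK)$, both $\tilde m$ and $\tilde mh$ are quasi-invariant and ergodic under $\Gamma$. So they are either equivalent or singular. Therefore the Borel subgroup
\[
H=\{h\in O(\cK):\tilde mh\sim\tilde m\}
\]
has $\nu(H)>0$. As $\lambda_v\ll\tilde m$, we get $\tilde m(T_vH)>0$ almost everywhere. Thus $m$ is carried by the union $\cI_0$ of the countably many $H$-orbits of positive $\tilde m$-measure. This union is $\Gamma$-invariant.

The action of $H$ is free, so each of these orbits gives a nonzero right quasi-invariant measure on the standard Borel group $H$. By the Mackey--Weil theorem \cite[Theorem~7.1]{Ma}, such a group has a second countable locally compact group topology with the same Borel sets, and each such measure is equivalent to Haar measure. For an open subgroup $H'$, the set $\cI_0/H'$ is countable. So $v\mapsto T_vH'$ is a discrete section.

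\smallskip
\emph{Step 4. The group $H$ is totally disconnected.}
By the Gleason--Yamabe theorem \cite{MZ}, $H$ has an open subgroup with arbitrarily small compact normal subgroups having Lie quotients. Suppose that the identity component of $H$ is nontrivial. Then there are an open subgroup $H'$ and a compact normal subgroup $K$ of $H'$ such that $H'/K$ is a connected Lie group of positive dimension. In particular $K$ is Haar-null.

The section $T_vH'$ takes its values in one orbit $\Gamma T_0H'\cong\Gamma/\Lambda$. The formula $\gamma T_0=T_0\rho(\gamma)$ defines a homomorphism $\rho\colon\Lambda\to H'$. By Corollary~\ref{cor:ext} and Lemma~\ref{lem:lift}, our section lifts to a section $v\mapsto g(v)\rho^{-1}(K)$ of $\Gamma/\rho^{-1}(K)$.

Write $g(v)^{-1}T_v=T_0h(v)$ with $h(v)\in H'$. The class of $h(v)$ in $H'/K$ does not depend on the representative $g(v)$, and it is invariant under the $t_i$. So it is a constant $h_0K$. Then $m$ is carried by $\Gamma T_0h_0K$, a countable union of $\tilde m$-null sets. This is a contradiction.

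\smallskip
By van Dantzig's theorem, $H$ has open subgroups $H_j$ with trivial intersection. The Borel maps $\cI_0\to\cI_0/H_j$ separate points, so they generate the Borel $\sigma$-algebra. Hence $T_v$ is a measurable function of the discrete sections $T_vH_j$.
\end{proof}

The next result shows that an infinitesimally invariant notion of direction forces prodiscrete sections to degenerate.

\begin{prop}\label{prop:atom}
Let $\Gamma$ act by homeomorphisms on a Polish space $Z$. Let $u\colon Z\times Z\to\R^l$ be bounded and Borel, and write $u_{ab}=u(z_a,z_b)$. Suppose that for every $z\in Z$, as $(z_1,z_2,z_3)\to(z,z,z)$ through triples with $u_{ab}\ne0$ for all $a\ne b$, we have
\begin{enumerate}
\item $u(\gamma z_1,\gamma z_2)-u_{12}\to0$ for each $\gamma\in\Gamma$;
\item $u_{12}+u_{21}\to0$;
\item $\liminf\big(\langle u_{12},u_{13}\rangle+\langle u_{21},u_{23}\rangle+\langle u_{31},u_{32}\rangle\big)\ge1$.
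\end{enumerate}
Then the law $m$ of any prodiscrete section $\theta$ satisfies $(m\times m)\{u=0\}>0$.
\end{prop}

\begin{proof}
Suppose not. Let $\theta$ be a function of discrete sections $\tau_j\colon\Omega\to D_j$. Let $\kappa_j(v)$ be the conditional law of $\theta$ given the values $\tau_1(v),\dots,\tau_j(v)$. Apply Lemma~\ref{lem:cond} to $Z\times\prod_jD_j$, partitioned by the coordinates in $D_1,\dots,D_j$, and project to $Z$. This shows that $(\kappa_j)$ is almost equivariant.

Put $z_1=\theta(v)$, and draw $z_2,z_3$ independently from $\kappa_j(v)$. The law of this triple is symmetric, has marginals $m$, and is absolutely continuous with respect to $m^3$. So $u_{ab}\ne0$ almost surely for $a\ne b$. By martingale convergence, the diameter of the triple tends to $0$ in probability as $j\to\infty$. The limits (1)--(3) are uniform for $z$ in a compact set. As $m$ is tight, they hold in probability.

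Consider the uniformly bounded functions
\[
F_j(v)=\int u(\theta(v),z)\,d\kappa_j(v)(z).
\]
By (1) and almost equivariance, $\E\|F_j\circ t_i-F_j\|^2\to0$. By (2) and symmetry, $\E F_j\to0$. So \eqref{eq:poincare} gives $\E\|F_j\|^2\to0$. But $\E\|F_j\|^2=\E\langle u_{12},u_{13}\rangle$, and its lower limit is at least $1/3$ by (3) and symmetry.
\end{proof}

\begin{cor}\label{cor:order}
If a Polish $\Gamma$-space has an invariant Borel total order, then each of its prodiscrete sections takes its values in one orbit.
\end{cor}

\begin{proof}
Let $u(z_1,z_2)$ be $1$, $0$ or $-1$ according as $z_1<z_2$, $z_1=z_2$ or $z_1>z_2$. The expressions in (1) and (2) vanish, and the sum in (3) is $1$. So the law of the section has an atom.
\end{proof}

\section{Actions on intervals and frame bundles}\label{s:actions}

We treat ordered groups first, since they occur in the point stabilizers of groups of diffeomorphisms.

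\begin{thm}\label{thm:LO}
Every countable left-orderable group is expander-free.
\end{thm}

\begin{proof}
Suppose that $(f_n)$ is a weak embedding into such a group $\Gamma=\{\gamma_1,\gamma_2,\dots\}$. Consider the sections $\tau$ of countable $\Gamma$-sets that have an invariant total order; the one-point set gives one. Put
\[
\Phi(\tau)=\sum_k2^{-k}\,\mathbb P\{\gamma_k\tau(v)=\tau(v)\}.
\]
The product of a minimizing sequence is a prodiscrete section of a lexicographically ordered Polish space. By Corollary~\ref{cor:order} it takes its values in one orbit. So $\Phi$ attains its minimum at a section $\tau$ of an ordered set $D=\Gamma/\Lambda$. By Lemma~\ref{lem:lift}, $\Lambda$ is nontrivial.

A countable left-orderable group acts faithfully on $\R$ by increasing homeomorphisms \cite[Theorem~6.8]{Gh}. Restricting to a component of the complement of the fixed set, we let $\Lambda$ act on $[0,1]$ with no interior global fixed point. Form the induced space
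\[
Z=\Gamma\times_\Lambda[0,1]\cong D\times[0,1],
\]
and let $h$ be its second coordinate. The group $\Gamma$ maps fibers to fibers by increasing homeomorphisms. So it preserves the lexicographic order.

By Lemma~\ref{lem:T}, $\tau(v)=\lim_\omega f_n(v_n)d_n$ for some $d_n\in D$. The map $y\mapsto\E\,h(f_n(v)(d_n,y))$ is an increasing homeomorphism of $[0,1]$. For $0<a<1$, let $y_n^a$ be the preimage of $a$. Then
\[
\sigma^a(v)=\lim\nolimits_\omega f_n(v_n)(d_n,y_n^a)
\]
is a section of $Z$ over $\tau$, nondecreasing in $a$, with $\E\,h(\sigma^a)=a$. Put $\sigma=\sigma^{1/2}$, and let $a_j$ decrease strictly to $1/2$. By ergodicity, almost everywhere $0<h(\sigma)<h(\sigma^{a_j})<1$. By monotonicity and convergence of the means, the intervals $I_j(v)=[\sigma(v),\sigma^{a_j}(v)]$ shrink to $\sigma(v)$ almost everywhere.

Choose a quasi-invariant probability measure $\tilde m$ on $Z$ of full support, with respect to which the law of $\sigma$ is absolutely continuous. Put $\kappa_j(v)=\tilde m(\,\cdot\mid I_j(v))$. If $c_i(v)=s$, then
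\[
s_*\kappa_j(v)=(s_*\tilde m)(\,\cdot\mid I_j(t_iv)).
\]
On the line, Lebesgue's differentiation theorem holds for any finite Borel measure and arbitrary intervals shrinking to a point that they contain. Almost surely $\sigma(t_iv)$ is a Lebesgue point of $ds_*\tilde m/d\tilde m$ at which this density is positive. Hence $(\kappa_j)$ is almost equivariant.

The measures $\lambda_j$ of Lemma~\ref{lem:measures} are prodiscrete by Theorem~\ref{thm:S}. For bounded continuous $\phi$ we have $\int\phi\,d\lambda_j(v)\to\phi(\sigma(v))$ in measure. So $\sigma$ is prodiscrete. By Corollary~\ref{cor:order}, it is a section of a countable ordered $\Gamma$-set. The stabilizer of $\sigma(v)$ is a proper subgroup of that of $\tau(v)$, as the latter fixes no interior point of its fiber. Thus $\Phi(\sigma)<\Phi(\tau)$, a contradiction.
\end{proof}

Now let $N$ be a closed connected manifold of dimension $l\ge1$, with a smooth Riemannian metric $g$. Let $\Gamma$ be a countable group of $C^1$ diffeomorphisms of $N$, and let $(f_n)$ be as in Section~\ref{s:sections}. The frame bundle $FN$ consists of the linear isomorphisms $\theta\colon\R^l\to T_xN$, $x\in N$. The group $\Gamma$ acts on it by homeomorphisms.

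\begin{lem}\label{lem:frames}
The space $FN$ has a prodiscrete section.
\end{lem}

\begin{proof}
Fix $y\in N$. The inner products on $T_yN$ form the Hadamard manifold $GL(l,\R)/O(l)$. Let $G_n(v)$ be the pullback of $g$ by $D_yf_n(v)$. The distance from $G_n(t_iv)$ to $G_n(v)$ equals the distance from $(s^*g)_x$ to $g_x$, where $s=c_{i,n}(v)$ and $x=f_n(v)y$. This is uniformly bounded because $N$ is compact.

Lemma~\ref{lem:bary} gives inner products $\bar G_n$ with $\sup_n\E\,d(\bar G_n,G_n)^2<\infty$. Let $\theta_n$ be a $\bar G_n$-orthonormal frame at $y$. The $g$-Gram matrix of $f_n(v)\theta_n$ is at distance $d(\bar G_n,G_n(v))$ from the identity. Frames for which this distance is at most a given constant form a compact set. So $\theta(v)=\lim_\omega f_n(v_n)\theta_n$ exists almost everywhere and is a section. Let $\sigma(v)$ be its base point.

Fix a continuous compactly supported probability density $b$ on $\R^l$. For a frame $\vartheta$ at $x$ and small $t>0$, let $b_{\vartheta,t}$ be the image of $b(w)\,dw$ under $w\mapsto\exp_x(t\vartheta w)$. When $t\vartheta(\supp b)$ is not within the injectivity radius, use normalized volume instead. For $\gamma\in\Gamma$, the maps
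\[
w\longmapsto t^{-1}(\gamma\vartheta)^{-1}\exp_{\gamma x}^{-1}\big(\gamma\exp_x(t\vartheta w)\big)
\]
tend to the identity in $C^1$ on compact sets as $t\to0$. So $\|\gamma_*b_{\vartheta,t}-b_{\gamma\vartheta,t}\|\to0$, and $\kappa_j(v)=b_{\theta(v),1/j}$ is almost equivariant. Volume is quasi-invariant. Lemma~\ref{lem:measures} and Theorem~\ref{thm:S} therefore give prodiscrete families of measures $\lambda_j$ with $\E\|\lambda_j-\kappa_j\|\to0$.

For smooth $\phi$ on $N$ we have $\int\phi\,d\lambda_j(v)\to\phi(\sigma(v))$ in measure, so $\sigma$ is prodiscrete. We also have, in measure,
\[
\int\arctan\big(j(\phi-\phi(\sigma(v)))\big)\,d\lambda_j(v)\longrightarrow\int\arctan\big(d\phi(\theta(v)w)\big)\,b(w)\,dw.
\]
So the right side is prodiscrete for every $b$. Letting $b$ concentrate at a point $w$, we see that $d\phi(\theta(v)w)$ is prodiscrete for all $\phi$ and $w$. Taking for $\phi$ the coordinates of an embedding of $N$ into Euclidean space shows that $\theta$ is prodiscrete.
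\end{proof}

\begin{thm}\label{thm:diff}
Every countable group of $C^1$ diffeomorphisms of a closed smooth manifold $N$ is expander-free.
\end{thm}

\begin{proof}
A subgroup of finite index preserves each component and embeds into the product of its restrictions to the components. By Corollary~\ref{cor:ext} we may assume that $N$ is connected and of positive dimension. Suppose that $(f_n)$ is a weak embedding into the group $\Gamma$.

For frames $\theta_1,\theta_2$ at $x_1,x_2$, put $u(\theta_1,\theta_2)=0$ if $x_1=x_2$. If $x_1\ne x_2$ are within the injectivity radius, let $u(\theta_1,\theta_2)$ be the unit vector in the direction of $\theta_1^{-1}\exp_{x_1}^{-1}(x_2)$. Otherwise let it be a fixed unit vector. In a chart, as $\theta_1,\theta_2\to\vartheta$ with $x_1\ne x_2$, we have
\[
u(\theta_1,\theta_2)=\frac{\vartheta^{-1}(x_2-x_1)}{\|\vartheta^{-1}(x_2-x_1)\|}+o(1).
\]
This gives condition (2) of Proposition~\ref{prop:atom}, and it gives (1) because the action is $C^1$. Condition (3) holds because the angles $A_1,A_2,A_3$ of a Euclidean triangle, possibly collinear, satisfy
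\[
\cos A_1+\cos A_2+\cos A_3=1+4\sin\frac{A_1}2\sin\frac{A_2}2\sin\frac{A_3}2\ge1.
\]
Apply that proposition to the section of Lemma~\ref{lem:frames}. The law of its base point has an atom $p\in N$. Hence $\Gamma/\Gamma_p$ has a section, where $\Gamma_p$ is the stabilizer of $p$.

Let $\Gamma_1$ be the kernel of the derivative $\Gamma_p\to GL(T_pN)$. Since $N$ is connected, Thurston's stability theorem \cite{Th} says that every nontrivial finitely generated subgroup of $\Gamma_1$ surjects onto $\mathbb Z$. Groups with this property are left-orderable \cite{BH}. By Theorem~\ref{thm:LO} and Corollaries~\ref{cor:HH} and~\ref{cor:ext}, $\Gamma_p$ is expander-free. This contradicts Lemma~\ref{lem:lift}.
\end{proof}

\section{Proper $C^*$-algebras associated to an expander-free group}\label{s:algebra}

In this section $\Gamma$ is expander-free, and we fix $R\ge1$ and $0<\varepsilon\le1$. We regard $P_R(\Gamma)$ as a subset of the space $V$ of Construction~\ref{c:HKT}. Two of its points are \emph{adjacent} if the union of their supports has diameter at most $R$. We write $Q[v]=\langle Qv,v\rangle$ for a positive operator $Q$, and $p=p_+-p_-$ for the coordinatewise decomposition of $p\in V$.

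\begin{lem}\label{lem:forms}
There is $\delta>0$ such that, for each finite $E\subset\Gamma$, there is a continuous family of positive definite forms $q_m$ on $V_E$, indexed by $m\in[0,\delta]^E$, with
\begin{enumerate}
\item $q_m[\delta_x-\delta_y]<\varepsilon^2$ for $x,y\in E$ with $d(x,y)\le R$;
\item $q_m[m-\nu]>1$ for all $\nu\in P_R(\Gamma)$ supported in $E$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $2\delta$ be the constant of Proposition~\ref{prop:D} for $R$ and $\varepsilon/20$. Both conditions are convex in the form and open in the pair $(q,m)$. By a partition of unity it suffices to treat one $m$. A semidefinite form is enough, since we may add a small multiple of the Euclidean form.

If $m$ has total mass less than $1/2$, take $q[v]=4(\sum_xv(x))^2$. Otherwise apply Proposition~\ref{prop:D} to the normalization of $m$. Let $\bar\xi$ be the corresponding mean of the $\xi_x$, and put
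\[
q[v]=100\,\Big\|\sum_xv(x)(\xi_x-\bar\xi)\Big\|^2 .
\]
Then (1) holds. The sum vanishes at $v=m$, and $\|\sum_x\nu(x)\xi_x\|\ge1-\frac1{20}$. Hence $q[m-\nu]\ge100(1-\frac1{20}-\frac1{\sqrt2})^2>1$.
\end{proof}

\begin{constr}
Decrease $\delta$ so that $2\delta|B(e,R)|\le1$. Every $\nu\in P_R(\Gamma)$ then has an atom of mass at least $2\delta$. Put
\[
L=2/\delta,\qquad r=LR/\varepsilon,\qquad E=B(e,3r+3R),
\]
and take the forms $q_m$ for this $E$. Define $\phi,\psi\in V_E$ by
\[
\phi(z)=\frac\varepsilon R(r-|z|)_+,\qquad\psi(z)=\frac\varepsilon R(|z|-r-R)_+\qquad(z\in E).
\]
For $p\in V$, let $m(p)=\min(p_+,\delta)|_E$ and
\[
Q_e(p)[v]=q_{m(p)}[v|_E]+\langle\phi,v\rangle^2+\langle\psi,v\rangle^2+L^2\|v|_{\Gamma\setminus E}\|^2 .
\]
For $x\in\Gamma$ put $Q_x(p)[v]=Q_e(x^{-1}p)[x^{-1}v]$.

Call $x$ a \emph{peak} of $p$ if $p(x)>\delta/2$. Choose a continuous $\chi\colon\R\to[0,1]$ equal to $0$ on $(-\infty,\delta/2]$ and to $1$ on $[\delta,\infty)$. Put $a_x=\chi(p(x))$ and $a_\infty=(1-\sum_xa_x)_+$, and define
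\[
Q(p)=\frac{a_\infty L^2+\sum_xa_xQ_x(p)}{a_\infty+\sum_xa_x}.
\]
The map $Q$ is equivariant, and norm continuous on each $V_F$. Since $[0,\delta]^E$ is compact, $Q(p)$ and $Q(p)^{-1}$ are uniformly bounded.
\end{constr}

\begin{lem}\label{lem:Q}
Let $\nu\in P_R(\Gamma)$ and suppose that $Q(p)[p_+-\nu]<1$. Then:
\begin{enumerate}
\item $p$ has a peak, and every peak is within $3r+2R$ of every point of $\supp\nu$;
\item $Q(p)[\nu-\nu']\le3\varepsilon^2$ for every $\nu'$ adjacent to $\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
If $a_\infty>0$, then $\max p<\delta$ and $L^2\|p_+-\nu\|^2\ge L^2\delta^2>1$. So in any case there is a peak $x$ with $Q_x(p)[p_+-\nu]<1$. By equivariance we may assume $x=e$.

If $\phi$ vanished on $\supp\nu$, we would have $\langle\phi,p_+-\nu\rangle\ge Lp(e)>1$. So $\supp\nu\subset B(e,r+R)$, where $\psi$ vanishes. Suppose that $z$ is a peak with $|z|>2r+R$. If $z\in E$, then $\langle\psi,p_+-\nu\rangle\ge Lp(z)>1$. If $z\notin E$, the last term of $Q_e(p)[p_+-\nu]$ exceeds $1$. So all peaks lie in $B(e,2r+R)$, which proves (1).

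If $\max p\le\delta$, then $m(p)=p_+|_E$, contradicting Lemma~\ref{lem:forms}(2). Hence $a_\infty=0$. By (1), $\nu$ and $\nu'$ are supported in $zE$ for every peak $z$. Their difference is a convex combination of vectors $\delta_y-\delta_{y'}$ with $y,y'\in zE$ and $d(y,y')\le R$. So each of the first three terms of $Q_z(p)[\nu-\nu']$ is at most $\varepsilon^2$, and the fourth vanishes. This proves (2).
\end{proof}

The next construction treats $p_+$ and $p_-$ as dual variables, as in Minty's parametrization of a monotone operator.

\begin{constr}
For $s\in[0,1]$ put $Q_s(p)=(1-s)Q(p)+sL^2$. For $\nu\in P_R(\Gamma)$ define
\[
\alpha_\nu^s(p)=Q_s(p)^{1/2}(p_+-\nu)-L^2Q_s(p)^{-1/2}p_- .
\]
This lies in $V$, since $Q_s(p)-L^2$ is a finitely supported matrix. As $\langle p_+,p_-\rangle=0$,
\begin{equation}\label{eq:norm}
\|\alpha^s_\nu(p)\|^2=Q_s(p)[p_+-\nu]+L^4Q_s(p)^{-1}[p_-]+2L^2\langle\nu,p_-\rangle,
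\end{equation}
and all three terms are nonnegative. Let $\cS=C_0(-1,1)\subset C_0(\R)$, with trivial action. For $f\in\cS$ put
\[
\beta^s_\nu(f)(t,p)=f\big(Lte_0+\alpha^s_\nu(p)\big),\qquad\beta_\nu=\beta_\nu^0 .
\]
Each $\beta_\nu^s$ is a $*$-homomorphism, and $\gamma\circ\beta^s_\nu=\beta^s_{\gamma\nu}$. The function $\beta_\nu^s(f)$ vanishes wherever $\|\alpha_\nu^s(p)\|\ge1$.
\end{constr}

\begin{prop}\label{prop:bott}
The following hold.
\begin{enumerate}
\item Each $\beta_\nu^s(f)$ belongs to $\cA(V)$ and is norm continuous in $(s,\nu)$.
\item The family $(\beta_\nu)$ is homotopic, through continuous equivariant families of homomorphisms $\cS\to\cA(V)$, to the constant family $f\mapsto\beta_V(f(L\,\cdot))$.
\item The $C^*$-subalgebra $A_{R,\varepsilon}$ of $\cA(V)$ generated by all $\beta_\nu(\cS)$ is a separable proper $\Gamma$-$C^*$-algebra.
\item For adjacent $\nu,\nu'$ we have $\|\beta_\nu(f)-\beta_{\nu'}(f)\|\le o_f(\varepsilon)$, where $o_f(\varepsilon)$ depends only on $f$ and $\varepsilon$, and tends to $0$ with $\varepsilon$.
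\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\nu$ range over one closed simplex. Let $F_0$ be the $(3r+2R)$-neighborhood of its vertex set, and put $F=F_0E$. If $\|\alpha_\nu^s(p)\|<1$, then by \eqref{eq:norm} either $Q(p)[p_+-\nu]<1$ or $L\|p_+-\nu\|<1$. In both cases all peaks of $p$ lie in $F_0$.

Whenever all peaks of $p$ lie in $F_0$, the operator $Q_s(p)=Q_s(p|_F)$ preserves $V_F$ and equals $L^2$ on its orthogonal complement. Then
\begin{equation}\label{eq:split}
\alpha_\nu^s(p)=\alpha_\nu^s(p|_F)+Lp|_{\Gamma\setminus F},\qquad\alpha_\nu^s(p|_F)\in V_F.
\end{equation}
Let $a$ be the restriction of $\beta^s_\nu(f)$ to $[0,\infty)\times V_F$. It is jointly continuous in $(s,\nu,t,p)$. By \eqref{eq:norm} its support lies in a compact set independent of $(s,\nu)$. By \eqref{eq:split}, it belongs to $\cA(V_F)$.

It remains to see that $\beta_\nu^s(f)$ is the radial extension of $a$. If all peaks of $p$ lie in $F_0$, the two agree at $(t,p)$ by \eqref{eq:split}. Otherwise $\beta_\nu^s(f)(t,p)=0$. If there is a peak in $F\setminus F_0$, then $a(\cdot,p|_F)=0$. If there is a peak outside $F$, then $L\|te_0+p|_{\Gamma\setminus F}\|>1$. In both cases the radial extension vanishes at $(t,p)$ too.

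(2) At $s=1$ we have $\alpha_\nu^1(p)=L(p-\nu)$. Follow the homotopy in (1) by $f(L(te_0+p-s'\nu))$, with $s'$ going from $1$ to $0$.

(3) For even $f$, the function $\beta_\nu(f)$ is scalar-valued. These functions generate an invariant central subalgebra $C_0(W)$ of $A_{R,\varepsilon}$. It acts nondegenerately, because $\cS$ has an even approximate unit. The open sets $\{\beta_\nu(f)\ne0\}$ cover $W$. By \eqref{eq:norm} and Lemma~\ref{lem:Q}(1), $\beta_{\gamma\nu}(f)\beta_{\nu'}(f')=0$ unless the supports of $\gamma\nu$ and $\nu'$ are within $6r+4R$. For fixed $\nu,\nu'$ this leaves finitely many $\gamma$. So $\Gamma$ acts properly on $W$.

(4) If either function is nonzero at $(t,p)$, then Lemma~\ref{lem:Q}(2) gives
\[
\|\alpha_\nu^0(p)-\alpha_{\nu'}^0(p)\|^2=Q(p)[\nu-\nu']\le3\varepsilon^2.
\]
So $f$ is applied to two self-adjoint elements of norm at most $3$ and at distance at most $\sqrt3\varepsilon$. Approximate $f$ by polynomials on $[-3,3]$.
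\end{proof}

\section{Proofs of the main theorems}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $Y=P_{R_0}(\Gamma)$ with $R_0\ge1$, and let $x\in KK_*^\Gamma(C_0(Y),B)$ represent an element of $\ker\mu_B$. A continuous equivariant family $\varphi=(\varphi_\nu\colon\cS\to A)_{\nu\in Y}$ defines an equivariant homomorphism
\[
\hat\varphi\colon C_0(Y)\otimes\cS\to C_0(Y,A),\qquad\hat\varphi(h\otimes f)(\nu)=h(\nu)\varphi_\nu(f).
\]
Let $x_\varphi\in\Ktop_{*+1}(\Gamma;B\otimes A)$ be the class of $\hat\varphi^*(x\otimes1_A)$. It is natural in $A$ and invariant under homotopies of $\varphi$. For the constant family $\mathrm{id}\colon\cS\to\cS$, the class $x_{\mathrm{id}}$ is the suspension of the class of $x$. So it lies in the kernel of assembly, and we must show that it vanishes.

\smallskip
\emph{Step 1. Passing to a sequence.}
For integers $k\ge R_0$, let $A_k=A_{k,1/k}$ and $\beta^k$ be given by Proposition~\ref{prop:bott}. Put $b_k=\beta^k_{\delta_e}$ and
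\[
D=\Big\{(f,(a_k))\in\cS\oplus\prod_kA_k:\ \|a_k-b_k(f)\|\to0\Big\}.
\]
This is a separable $C^*$-algebra. By Proposition~\ref{prop:bott}(4), $\|\beta_\nu^k(f)-b_k(f)\|\to0$ uniformly for $\nu$ in compact subsets of $Y$. Taking $\nu=\delta_\gamma$ shows that $(b_k)$ is asymptotically invariant, so $D$ is $\Gamma$-invariant. It also follows that
\[
\varphi_\nu(f)=(f,(\beta^k_\nu(f))_k)
\]
is a continuous equivariant family of homomorphisms $\cS\to D$. The coordinate maps send $x_\varphi$ to $x_{\mathrm{id}}$ and to the classes $x_{\beta^k}$.

\smallskip
\emph{Step 2. Exactness.}
Put $C_k=(B\otimes A_k)\rtr\Gamma$. We claim that
\begin{equation}\label{eq:exact}
0\to\bigoplus_kC_k\to(B\otimes D)\rtr\Gamma\xrightarrow{\ \pi\ }(B\rtr\Gamma)\otimes\cS\to0
\end{equation}
is exact. Only exactness in the middle needs proof. Let $\pi_k$ be the coordinate map to $C_k$. The maps $\pi$ and $\pi_k$ form a faithful family, since minimal tensor products and reduced crossed products preserve faithful families.

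The canonical homomorphism $B\rtr\Gamma\to M(C_k)$ asymptotically commutes with $b_k\colon\cS\to M(C_k)$, by asymptotic invariance. Since $\cS$ is nuclear, we obtain a homomorphism
\[
\Theta\colon(B\rtr\Gamma)\otimes\cS\to\prod_kM(C_k)\Big/\bigoplus_kM(C_k).
\]
The class of $(\pi_k(z))_k$ equals $\Theta(\pi(z))$ for all $z$, as one checks on generators. So $\pi(z)=0$ implies $\|\pi_k(z)\|\to0$. By faithfulness, $z$ then lies in $\bigoplus_kC_k$.

\smallskip
\emph{Step 3. Conclusion.}
The assembly image of $x_\varphi$ is killed by $\pi_*$. By \eqref{eq:exact} it comes from $\bigoplus_kK_{*+1}(C_k)$. Hence $\mu_{B\otimes A_k}(x_{\beta^k})=0$ for large $k$. The algebra $B\otimes A_k$ is proper, so $x_{\beta^k}=0$ by Theorem~\ref{thm:proper}.

Push this equation forward along $A_k\subset\cA(V)$. By Proposition~\ref{prop:bott}(2) we get $(\beta_V\circ\iota)_*x_{\mathrm{id}}=0$, where $\iota\colon\cS\to C_0(\R)$ is the homotopy equivalence $f\mapsto f(L\,\cdot)$. Theorem~\ref{thm:bott} now gives $x_{\mathrm{id}}=0$.
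\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
The four assertions are Theorem~\ref{thm:diff}, Theorem~\ref{thm:LO}, Corollary~\ref{cor:HH} and Corollary~\ref{cor:ext}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The group is expander-free by Theorem~\ref{C}(1), so Theorem~\ref{B} applies.
\end{proof}

\end{document}
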